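\documentclass[a4paper,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\be}{\mathbf e}
\newcommand{\e}{\varepsilon}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\ent}{\operatorname{ent}}
\newcommand{\KL}{\operatorname{KL}}

\begin{document}

\title[The Arrhenius law at fixed temperature]{Restricted ensembles, low-lying spectrum\\ and the Arrhenius law at fixed temperature}
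\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study reversible single-site dynamics for finite-range spin systems in a domain of linear size $L$, at a fixed temperature where several phases coexist. Under two hypotheses that concern equilibrium only, we prove that for every $k$ the $k$-th eigenvalue of the generator is $\exp\{-(\Gamma_k+o(1))L^{d-1}\}$, where $\Gamma_k$ is the depth of the $k$-th deepest well of the macroscopic free energy. We show that the metastable states on these time scales are exactly the restricted ensembles of the wells, and that their lifetimes are asymptotically exponential. No monotonicity is used. In dimension $d\ge3$ the hypotheses hold for the Ising model at every subcritical temperature and for low-temperature Potts models, with general domains and boundary conditions. In particular, we find the exponential rate of the Ising spectral gap with free or periodic boundary conditions.
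\end{abstract}

\maketitle

\section{Metastability at fixed temperature}

\subsection{Phenomenology and the Arrhenius law}

For Lebowitz and Penrose \cite{LP}, a metastable state is a restricted ensemble, that is, the equilibrium measure conditioned on a set that the system is slow to leave. Its lifetime is traditionally predicted by the Arrhenius law. One chooses an order parameter, computes the free energy as a function of it, and exponentiates the height of the lowest pass out of the well. For a short-range lattice system of diameter $L$ at phase coexistence, the order parameter is the macroscopic arrangement of the phases. The free energy is carried by the interfaces and is of order $L^{d-1}$.

One half of this law is easy, since a pass is a bottleneck. The other half says that there are no other bottlenecks. At fixed temperature a macroscopic profile stands for exponentially many configurations, and these could be separated by barriers that the order parameter does not see. We prove that, at surface order, such hidden barriers do not exist. The whole low-lying spectrum, the metastable states and their lifetimes can then be read from the equilibrium free energy.

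\subsection{A short review}

For small-noise diffusions and for finite systems at vanishing temperature, the corresponding theory is classical \cite{FW,HKS,BEGK}. The exponents of the small eigenvalues are the depths of the wells, or equivalently the lengths in a persistence bar code \cite{LNV}. These results rest on recurrence to very small sets. Bianchi and Gaudilli\`ere \cite{BG}, and later with Milanesi \cite{BGM}, replaced this recurrence by a hypothesis on local relaxation times. They pointed out that the difficulty is thereby moved to the estimation of these times, and they singled out the Ising model at fixed temperature as a case where the exponential law and sharp relaxation estimates were missing.

In the plane, much is known about this model. The exponent of the gap in a square with free boundary conditions was found by Martinelli \cite{Ma} at low temperature, and up to criticality in \cite{CGMS}. Schonmann and Shlosman \cite{SS} treated nucleation in a small field. Gaudilli\`ere, Milanesi and Vares \cite{GMV} proved the exponential law for that problem in a Wulff-shaped domain. With plus boundary conditions, polynomial mixing was obtained recently \cite{GG}. These works use planar contours and particular geometries.

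For $d\geq 3$, mixing is known to be slow at surface order, with unmatched constants \cite{Th,BCT}, and the Ising dynamics on the torus is known to equilibrate quickly from a random ground state \cite{GS}. The statics, on the other hand, is well understood through the $L^1$ theory of phase coexistence \cite{BIV,CP,Bo1,Bo2}. The closest dynamical uses of this theory are by Wouts \cite{Wo}, who derived lower bounds on relaxation times from barriers of the surface energy, and by Bodineau, Graham and Wouts \cite{BGW}, who used monotonicity to bound the time needed to nucleate and grow a droplet. To our knowledge, the exponent of the gap was not known for $d\ge3$ even in a free cube at low temperature. We also know of no description of the higher eigenvalues.

\subsection{Starting ideas}

Our main tool is a Poincar\'e inequality for the restricted ensemble around an arbitrary profile (Theorem~\ref{th:local}). It comes from three observations.

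First, a profile made of pure phases is an extreme point among the profiles that can occur. Conditioning on it can therefore be replaced by a \emph{linear} tilt, namely a field of size $b/L$ which favours the prescribed phase at each point. The tilted measure still has finite range. (Linear tilts play a similar role in localization schemes \cite{CE}.)

Second, if $b$ is large, this field imposes the local statistics and the entropy of the favoured phase, whatever the boundary condition. For a Bernoulli phase, Ornstein's theory \cite{OW} turns this information into a coupling with a small density of disagreements.

Third, a small density is enough. Two copies of the system need only agree on a grid of $O(L^{d-1})$ sites, and repairing a small fraction of these sites has a small cost at surface order. We never have to locate a microscopic interface.

Section~\ref{s:results} contains the statements, Sections~\ref{s:grids}--\ref{s:exp} the general proofs, and Section~\ref{s:examples} the examples.

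\section{Model and results}\label{s:results}

\subsection{Spin systems, phases and profiles}

Fix $d\geq2$, a finite spin set $S$, a range $r$ and a constant $C_0$. Distances are taken in the sup norm, $\theta_x$ is the shift, and
\[
N=L^{d-1}.
\]
Let $\Omega$ be the unit torus or a bounded open subset of $\R^d$ with $|\partial\Omega|=0$. In the first case $\Lambda_L=(\Z/L\Z)^d$ and all sites are called \emph{bulk sites}. In the second case $\Lambda_L\subset\Z^d$ differs from $L\Omega\cap\Z^d$ only within distance $C_0$ of $L\partial\Omega$, and the bulk sites are the points of $L\Omega\cap\Z^d$ at distance more than $C_0+r+1$ from $L\partial\Omega$.

Let $U$ be a function on $S^{\Z^d}$ that depends on the spins within distance $r$ of the origin. On $S^{\Lambda_L}$ we consider the probability measure
\[
\mu\propto\exp\Big\{-\sum_{x\in\Lambda_L}U_{L,x}\Big\}.
\]
Here $U_{L,x}$ depends on the spins within distance $r$ of $x$, $|U_{L,x}|\le C_0$, and $|U_{L,x}-U\circ\theta_x|\leq C_0/L$ for bulk sites. This allows arbitrary boundary conditions and external fields of order $1/L$. The temperature is included in $U$.

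Write $\sigma\sim\sigma'$ if the two configurations differ at exactly one site. The process $X$ is any continuous-time chain, reversible for $\mu$, that jumps from $\sigma$ to each $\sigma'\sim\sigma$ at a rate in $[1/C_0,C_0]$ and makes no other jump. We denote by $\mathcal L$ its generator, by $\cD$ its Dirichlet form, by $\|\cdot\|$ the norm of $\ell^2(\mu)$, and by $0=\gamma_1<\gamma_2\le\gamma_3\le\cdots$ the eigenvalues of $-\mathcal L$. Our first hypothesis concerns the infinite-volume phases.

\begin{itemize}
\item[(H1)] The translation invariant Gibbs measures of $U$ are the mixtures of finitely many distinct measures $\mu^1,\dots,\mu^q$, each of which is a factor of an i.i.d.\ field.
\end{itemize}

The $\mu^j$ are ergodic, hence linearly independent. We can therefore fix a local \emph{order parameter} $w=(w_1,\dots,w_q)$ with $\mu^j(w)=\be_j$, the $j$-th basis vector of $\R^q$. We take $r$ large enough to be a range for $w$. The \emph{profile} $\pi_L(\sigma):\Omega\to\R^q$ equals $w(\theta_x\sigma)$ on $(x+[0,1)^d)/L$ for each bulk site $x$, and $0$ elsewhere. It belongs to the ball $\cP$ of radius $\|w\|_\infty$ in $L^\infty(\Omega;\R^q)$. With the weak$^*$ topology, $\cP$ is compact and has a metric dominated by the $L^1$ distance. We write $\langle u,v\rangle=\int_\Omega u\cdot v$.

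\begin{itemize}
\item[(H2)] Under $\mu$, the profile $\pi_L$ satisfies a large deviation principle in $\cP$, with speed $N$ and lower semicontinuous rate function $I$. If $I(u)<\infty$, then $u$ takes its values in $\{\be_1,\dots,\be_q\}$.
\end{itemize}

\begin{remark}
By compactness, a large deviation principle always holds along subsequences, and our results hold along them too. The real content of (H2) is that fine mixtures of phases cost more than surface order. On $\{I<\infty\}$ the weak$^*$ and $L^1$ topologies coincide, since there
\begin{equation}\label{eq:extreme}
\langle u,u-v\rangle=|\{u\neq v\}|.
\end{equation}
\end{remark}

We assume (H1) and (H2) throughout. Inequalities involving $N$ are meant for large $L$. The threshold may depend on the parameters fixed beforehand, but never on a test function or an initial configuration. The letter $C$ denotes constants that depend only on the model.

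\subsection{Wells and low-lying spectrum}

For $I(u)\le z<\infty$, let $W(u,z)$ be the connected component of $u$ in the compact set $\{I\le z\}$. The \emph{communication height} between two profiles of finite rate is
\[
\Phi(u,v)=\inf\{z:\ v\in W(u,z)\}.
\]
A finite infimum is attained, because a decreasing intersection of compact connected sets is connected. Set $\Gamma_1=\infty$ and, for $k\geq2$,
\begin{equation}\label{eq:Gamma}
\Gamma_k=\sup_{u_1,\dots,u_k\in\{I<\infty\}}\ \min_{i\ne j}\ \big[\Phi(u_i,u_j)-\max(I(u_i),I(u_j))\big]\ \geq 0 .
\end{equation}
For $a>0$, an \emph{$a$-well} is a set $W(u,I(u)+a)$ on which $I$ is minimal at $u$. We call such a $u$ a \emph{bottom} of the well. Given distinct $a$-wells $W_1,\dots,W_k$ with bottoms $u_1,\dots,u_k$, we say that open sets $O_i\supset W_i$ are \emph{adapted} if their closures are disjoint and $I>I(u_i)+a$ on $\partial O_i$.

\begin{lemma}\label{lem:wells}
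Distinct $a$-wells are disjoint, and there are at least $k$ of them if and only if $\Gamma_k>a$. Any finite family of $a$-wells has arbitrarily small adapted neighbourhoods.
\end{lemma}
\begin{proof} See Section~\ref{s:topology}. \end{proof}

Thus $\Gamma_k$ is the depth of the $k$-th deepest well. Our main result is the following.

\begin{theorem}[Arrhenius law]\label{th:spectrum}
For every $k\ge2$,
\[
\lim_{L\to\infty}\frac{1}{L^{d-1}}\ln\gamma_k=-\Gamma_k .
\]
Moreover $\Gamma_2<\infty$, $\lim_k\Gamma_k=0$, and the total variation mixing time is $e^{(\Gamma_2+o(1))N}$.
\end{theorem}
\begin{proof} See Section~\ref{s:spectrum}. \end{proof}

\subsection{Restricted ensembles, local thermalization and transition times}

For a set $\cR$ of configurations we write $\mu_\cR=\mu(\cdot\,|\,\cR)$. The absence of hidden barriers takes the following form.

\begin{theorem}[Local Poincar\'e inequality]\label{th:local}
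Let $I(u)<\infty$ and $\e>0$. For every small enough open neighbourhood $O$ of $u$, the set $\cR=\{\pi_L\in O\}$ satisfies, for all $f$,
\[
\mu(\cR)\var_{\mu_\cR}(f)\le e^{\e N}\cD(f).
\]
\end{theorem}
\begin{proof} See Section~\ref{s:local}. \end{proof}

Now fix $a>0$ with $\Gamma_{k+1}<a<\Gamma_k$. Let $W_1,\dots,W_k$ be the $a$-wells, $u_i$ their bottoms, $O_i$ adapted neighbourhoods, and $\cR_i=\{\pi_L\in O_i\}$. The next theorem says that the measures $\mu_{\cR_i}$ are metastable on the time scale $e^{aN}$, and that there is no other metastable state.

\begin{theorem}[Local thermalization]\label{th:thermal}
There is $c>0$ such that the following holds.
\begin{itemize}
\item[i)] Started from $\mu_{\cR_i}$, the process stays in $\cR_i$ up to time $e^{aN}$ with probability at least $1-e^{-cN}$. Up to that time its law is within $e^{-cN}$ of $\mu_{\cR_i}$ in total variation.
\item[ii)] For every initial configuration and every $t\geq e^{aN}$, the law of $X(t)$ is within $e^{-cN}$, in total variation, of a mixture of $\mu_{\cR_1},\dots,\mu_{\cR_k}$.
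\end{itemize}
\end{theorem}
\begin{proof} See Section~\ref{s:thermal}. \end{proof}

Suppose that $k\geq2$. To measure the lifetime of the first well (the numbering is arbitrary) we use the soft transition time of \cite{BG,BGM}. Let $\cT$ be the first ring of an independent Poisson clock of rate $\lambda=e^{-aN}$ at which $X$ is in $B=\cR_2\cup\dots\cup\cR_k$. Set
\[
\Delta=\min_{j\neq1}\Phi(u_1,u_j)-I(u_1)\in(a,\infty).
\]

\begin{theorem}[Transition law]\label{th:exp}
If the $O_i$ are small enough, there are $c>0$ and $\phi=e^{-(\Delta+o(1))N}$ such that
\[
\sup_{t\geq0}\big|\PP_{\mu_{\cR_1}}(\cT>t)-e^{-\phi t}\big|\le e^{-cN},
\qquad \phi\,\mathbb E_{\mu_{\cR_1}}[\cT]\to1 .
\]
\end{theorem}
\begin{proof} See Section~\ref{s:transition}. \end{proof}

\subsection{Ising and Potts models}\label{s:potts}

Let $d\geq3$ and $S=\{1,\dots,q\}$, and give energy $-\beta$ to each pair of equal neighbouring spins. The Ising model is the case $q=2$. Call $\beta$ \emph{regular} if it is above the slab threshold of the associated random-cluster model and if the free and wired random-cluster measures coincide. All large $\beta$ are regular \cite{Gr}. For $q=2$, \emph{every} $\beta>\beta_c$ is regular \cite{Bo1,Bo2}. We take for $w_i$ the affine function of $\one_{\{\sigma_0=i\}}$ whose mean is $1$ in the $i$-th ordered phase and $0$ in the others.

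Let $\Omega$ be a connected polyhedral Lipschitz domain, and let $\partial_1,\dots,\partial_q$ be disjoint, possibly empty, relatively open polyhedral parts of $\partial\Omega$. We impose colour $i$ along $\partial_i$ and leave the rest of the boundary free, with the discretization of \cite{CP}. For $q=2$ we also allow the torus. Finally we add the energy $-L^{-1}\sum_x h(x/L)\cdot w(\theta_x\sigma)$, with $h$ continuous.

Let $\tau$ be the surface tension, a norm with the symmetries of the lattice. For $u$ of bounded variation with values in $\{\be_1,\dots,\be_q\}$ and jump set $J_u\subset\Omega$, put
\[
\mathcal F(u)=\int_{J_u}\tau(n)\,d\mathcal H^{d-1}
+\sum_{i}\int_{\partial_i\cap\{u\ne\be_i\}}\tau(n)\,d\mathcal H^{d-1}-\langle h,u\rangle ,
\]
where $n$ is the unit normal and boundary values are traces. For all other $u$ put $\mathcal F(u)=\infty$.

\begin{corollary}\label{cor:potts}
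For regular $\beta$, Theorems~\ref{th:spectrum}--\ref{th:exp} hold with $I=\mathcal F-\min\mathcal F$.
\end{corollary}
\begin{proof} See Section~\ref{s:check}. \end{proof}

For $q=2$ we identify a profile with the set $E$ occupied by the first phase. With free or periodic boundary conditions and $h=0$, the rate $I(E)$ is the $\tau$-perimeter of $E$ in $\Omega$. Then $\Phi(\emptyset,\Omega)$ is a min-max \emph{width} of $\Omega$: the smallest $z$ such that $\emptyset$ and $\Omega$ are joined by a connected family of sets of $\tau$-perimeter at most $z$.

\begin{theorem}[Tunnelling in the Ising model]\label{th:ising}
Let $d\geq3$, $q=2$, $\beta>\beta_c$ and $h=0$. Let $\Omega$ be the torus, or a rectangular box with free boundary conditions. Then $\Phi(\emptyset,\Omega)>0$ and
\[
\gamma_2=e^{-(\Phi(\emptyset,\Omega)+o(1))L^{d-1}},\qquad \gamma_3=e^{o(L^{d-1})}.
\]
For $\Omega=(0,A)\times(0,1)^{d-1}$ one has $\Phi(\emptyset,\Omega)=\tau(1,0,\dots,0)$ in each of the following cases:
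\begin{itemize}
\item[i)] $A\geq A_0(d)$, for any $\beta>\beta_c$;
\item[ii)] $A=1$ and $\beta\geq\beta_0(d)$.
\end{itemize}
\end{theorem}
\begin{proof} See Section~\ref{s:ising}. \end{proof}

\begin{remark}
Case ii) is the analogue for $d\ge3$ of the theorem of \cite{Ma}. For the cube at intermediate temperatures we do not evaluate the width, which is a purely geometric question about the norm $\tau$. In all our results the time scales are determined up to a factor $e^{o(N)}$. We do not obtain prefactors.
\end{remark}

\section{Working with grids and Bernoulli phases}\label{s:grids}

\subsection{Rough estimates}

Call a probability measure $\nu$ on $S^{\Lambda_L}$ \emph{admissible} if $\nu\propto\exp\{-\sum_xV_x\}$, where $V_x$ depends on the spins within distance $r$ of $x$ and $|V_x|\le C_0+1$. Set
\[
\cE_\nu(f)=\sum_\sigma\nu(\sigma)\sum_{\sigma'\sim\sigma}[f(\sigma')-f(\sigma)]^2 .
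\]
The forms $\cE_\mu$ and $\cD$ agree up to constant factors.

Let $0<\eta<1/4$ and $\ell=\lceil\eta L\rceil$. For $0\le j<\ell$, the \emph{grid} $G_j$ is the set of sites of $\Lambda_L$ having a coordinate congruent modulo $\ell$ to one of $j+1,\dots,j+2r$. (On the torus, coordinates are read in $\{0,\dots,L-1\}$.) We have $|G_j|\le CN/\eta$, and each site belongs to at most $2rd$ grids. The complement of $G_j$ splits into non-interacting cells, each contained in a cube of side $3\ell$. Let $E_j$ be the conditional expectation under $\nu$ given the spins on $G_j$.

\begin{lemma}\label{lem:rough}
For admissible $\nu$ and all $f$,
\begin{gather*}
\var_\nu(f)\le e^{CN}\cE_\nu(f),\qquad
\nu\big((f-E_jf)^2\big)\le e^{C\eta^{d-1}N}\cE_\nu(f),\\
\|E_jf\|_\infty^2\le e^{CN/\eta}\nu(f^2).
\end{gather*}
\end{lemma}

\begin{proof}
We use the standard path argument, as in \cite{Ma}. Consider $\nu$ on a region contained in a cube of side $n$, the other spins being frozen. Transform $\sigma$ into $\sigma'$ one site at a time, in lexicographic order. Let $\xi$ be an intermediate configuration, and let $\bar\xi$ be obtained by making the opposite choice between $\sigma$ and $\sigma'$ at every site. Only $O(n^{d-1})$ interaction terms involve both visited and unvisited sites, so
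\[
\nu(\sigma)\nu(\sigma')\le e^{Cn^{d-1}}\nu(\xi)\nu(\bar\xi).
\]
The pair $(\sigma,\sigma')$ is determined by $\bar\xi$ and the step taken from $\xi$. By Cauchy--Schwarz along the paths, the Poincar\'e constant is at most $n^de^{Cn^{d-1}}$.

This proves the first bound. The second follows by tensorization over the cells. The third holds because every configuration on $G_j$ has probability at least $e^{-C|G_j|}$.
\end{proof}

Take $\nu=\mu$ and $g=E_0f$ with $\eta$ small, and note that $\cD(g)\le2\cD(f)+CL^d\|f-g\|^2$. We obtain that for each $\e>0$ there is $K$ such that
\begin{equation}\label{eq:smooth}
\begin{gathered}
\|f-g\|^2+\cD(g)\le e^{\e N}\cD(f),\\
\|g\|_\infty^2\le e^{KN}\|f\|^2,\qquad \|g-\mu(f)\|_\infty^2\le e^{KN}\cD(f).
\end{gathered}
\end{equation}

\subsection{Screening by a weak field}

Let $Q_n=\{0,\dots,n-1\}^d$. Let $U_n$ and $M^i_n$ be the sums of $U\circ\theta_x$ and of $w_i\circ\theta_x$ over the sites $x$ whose $r$-neighbourhood lies in $Q_n$. Put $Z_n=\sum e^{-U_n}$ and $p=\lim n^{-d}\ln Z_n$. We use two classical facts about the entropy density $\ent(\cdot)$ of translation invariant measures on $S^{\Z^d}$.

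\begin{itemize}
\item[(F1)] The entropy density is affine and upper semicontinuous. One has $\ent(\rho)-\rho(U)\le p$, with equality if and only if $\rho$ is a Gibbs measure \cite[Chapter 15]{Ge}.
\item[(F2)] A factor $m$ of an i.i.d.\ field is \emph{finitely determined} \cite{OW}. That is, if ergodic measures $\rho_n$ converge weakly to $m$ and $\ent(\rho_n)\to\ent(m)$, then there are translation invariant couplings $(\xi,\xi')$ of $\rho_n$ and $m$ with $\PP(\xi_0\ne\xi_0')\to0$.
\end{itemize}

\begin{lemma}\label{lem:screen}
For every $\delta>0$ there are $\delta'>0$ and $n_0$ with the following property. Let $n\geq n_0$, $i\le q$ and $1/\delta'\le t\le\sqrt n$, and let $V:S^{Q_n}\to\R$ satisfy $\|V\|_\infty\le\delta'tn^{d-1}$. Then the probability measure
\[
\rho\propto\exp\Big\{-U_n+\frac tnM^i_n+V\Big\}
\]
can be coupled with the restriction of $\mu^i$ to $Q_n$ so that the mean number of disagreements is at most $\delta n^d$.
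\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples $\rho_n$ with $i$ fixed, $n\to\infty$ and $\delta'\to0$. Write $\KL$ for the relative entropy and $\rho^0_n=e^{-U_n}/Z_n$. By the DLR equations, the restriction of $\mu^i$ to $Q_n$ has density at most $e^{Cn^{d-1}}$ with respect to $\rho_n^0$. The measure $\rho_n$ minimizes $\rho\mapsto\KL(\rho|\rho_n^0)-\rho(\frac tnM_n^i+V)$. Comparing it with $\mu^i$ gives
\[
\KL(\rho_n|\rho^0_n)+\frac tn\big[\mu^i(M^i_n)-\rho_n(M^i_n)\big]\le Cn^{d-1}+2\|V\|_\infty\le(C+2)\delta'tn^{d-1}.
\]
Since $|M_n^i|\le Cn^d$, $t\le\sqrt n$ and $\KL\geq0$, it follows that
\begin{equation}\label{eq:KL}
\KL(\rho_n|\rho_n^0)=o(n^d),\qquad \rho_n(M_n^i)\geq(1-o(1))n^d .
\end{equation}

Tile $\Z^d$ with independent copies of $\rho_n$, and shift the result by an independent uniform offset $\omega\in(\Z/n\Z)^d$. The law $\tilde\rho_n$ of the resulting field $\xi$ is translation invariant and ergodic. Its entropy density is $n^{-d}$ times the entropy of $\rho_n$. Thus \eqref{eq:KL} gives
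\[
\ent(\tilde\rho_n)-\tilde\rho_n(U)\to p,\qquad\liminf\tilde\rho_n(w_i)\geq1 .
\]
By (F1), any weak limit point is a Gibbs measure, hence a mixture $\sum_j\alpha_j\mu^j$. Its mean of $w_i$ is $\alpha_i$, so $\alpha_i=1$. Therefore $\tilde\rho_n\to\mu^i$ and $\ent(\tilde\rho_n)\to p+\mu^i(U)=\ent(\mu^i)$. By (F2), for large $n$ there is an invariant coupling of $\xi$ with a field $\xi'$ of law $\mu^i$ such that $\PP(\xi_0\neq\xi_0')\le\delta$.

Take $\omega$ and $\xi'$ conditionally independent given $\xi$, so that the triple is translation invariant. The conditional law of $\omega$ given $\xi'$ is an $n\Z^d$-invariant function of $\xi'$. It is constant because $\mu^i$ is mixing, so $\omega$ and $\xi'$ are independent. Given $\omega=0$, the restrictions of $\xi$ and $\xi'$ to $Q_n$ therefore form a coupling of $\rho_n$ and $\mu^i$. By invariance, its mean number of disagreements is
\[
n^d\sum_{x\in Q_n}\PP(\xi_x\ne\xi_x',\ \omega=0)=n^d\,\PP(\xi_0\neq\xi'_0)\le\delta n^d,
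\]
a contradiction.
\end{proof}

\subsection{Relaxation in a tilted ensemble}

\begin{proposition}\label{prop:tilt}
Let $u\in\cP$ take its values in $\{\be_1,\dots,\be_q\}$, and let $\e>0$. If $b$ is large enough, the probability measure $\nu\propto e^{bN\langle u,\pi_L\rangle}\mu$ satisfies $\var_\nu(f)\le e^{\e N}\cE_\nu(f)$ for all $f$.
\end{proposition}

\begin{proof}
The tilt equals $\frac bL\sum_{x\text{ bulk}}u_x\cdot w\circ\theta_x$, where $u_x$ is the mean of $u$ over $(x+[0,1)^d)/L$. For any $b$, the measure $\nu$ is admissible when $L$ is large, so the constants $C$ below do not depend on $b$. Fix $\eta$ such that $C\eta^{d-1}\le\e$ in Lemma~\ref{lem:rough}. Let $\delta>0$, to be chosen in Step~2 in terms of $\e$ and $\eta$ only, and let $\delta'$ be given by Lemma~\ref{lem:screen}.

\emph{Step 1: a coupling with few disagreements.} Tile the lattice with cubes of side $n=\lfloor\zeta L\rfloor$. Call a tile $Q$ \emph{good} if it is made of bulk sites, avoids $G_0$, and satisfies
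\[
\|w\|_\infty\sum_{x\in Q}|u_x-\be_i|_1\le\tfrac12\delta'n^d\quad\text{for some }i .
\]
The tiles that meet $G_0$ contain at most $C\zeta L^d/\eta$ sites. Since $|\partial\Omega|=0$ and translations are continuous on $L^1$, we can fix $\zeta$ so small that the good tiles cover all but $\delta L^d$ sites of $\Lambda_L$.

Given all the spins outside a good tile, the law of its spins has the form considered in Lemma~\ref{lem:screen}, with
\[
t=bn/L,\qquad \|V\|_\infty\le Cn^{d-1}+\tfrac12\delta'tn^{d-1}.
\]
The first term accounts for the boundary of the tile and for the differences $U_{L,x}-U\circ\theta_x$. The second accounts for the differences $u_x-\be_i$. If $b$ is large enough, the lemma applies. Its conclusion is preserved under mixtures, so it also holds when we condition on only some of the outside spins.

Now fix two configurations on $G_0$, and sample the two conditional measures one good tile after the other. At each step both conditional laws can be coupled with the restriction of the same $\mu^i$, hence with each other, with at most $2\delta n^d$ disagreements on average. Sample the remaining spins in any way. This couples the two measures with at most $C\delta L^d$ disagreements on average.

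\emph{Step 2: coalescence.} Let $P_s$ be the semigroup of the heat-bath dynamics of $\nu$, with a rate-one clock at each site, at a time $s\in(0,1)$. Consider the Markov kernel
\[
T=E_0\,P_s\,\bar E,\qquad \bar E=\frac1\ell\sum_{j<\ell}E_j ,
\]
which preserves $\nu$. We couple two copies of one step of $T$ from arbitrary starting points.

Use Step~1 for $E_0$, and draw the same uniform index $j$ for both copies. Let $D$ be the set of disagreements on $G_j$ after $E_0$. Its mean size is at most $(2rd/\ell)\,C\delta L^d$. So $|D|\le C\delta N/\eta$ with probability at least $1/2$.

During $P_s$, use the same clocks for both copies. We ask that no clock rings in $G_j\setminus D$, that each clock in $D$ rings exactly once, and that both copies then choose one fixed spin value. All single-site conditional probabilities are at least $1/C$, so this can be arranged with probability at least $e^{-s|G_j|}(s/C)^{|D|}$. On this event the copies agree on $G_j$, and $E_j$ makes them equal. They therefore coalesce with probability at least
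\[
\alpha=\frac12\exp\Big\{-\frac{CN}{\eta}\Big(s+\delta\ln\frac Cs\Big)\Big\}.
\]
We choose $s$, and then $\delta$, so that $\alpha\geq e^{-\e N}$.

\emph{Step 3: the Poincar\'e inequality.} The operator $T^m-\nu$ has norm at most $2(1-\alpha)^m$ on $\ell^\infty$ and at most $2$ on $\ell^1(\nu)$. By interpolation, its norm on $\ell^2(\nu)$ is at most $1/2$ for $m=\lceil4/\alpha\rceil$. The three factors of $T$ are contractions of $\ell^2(\nu)$. So if $\nu(f)=0$ we have, with norms in $\ell^2(\nu)$,
\[
\|f\|_\nu\le2\|f-T^mf\|_\nu\le2m\big(\|f-E_0f\|_\nu+\|f-P_sf\|_\nu+\|f-\bar Ef\|_\nu\big).
\]
The spectral theorem gives $\|f-P_sf\|_\nu^2\le\cE_\nu(f)$, and Lemma~\ref{lem:rough} bounds the other two terms. Hence $\var_\nu(f)\le e^{4\e N}\cE_\nu(f)$, and $\e$ was arbitrary.
\end{proof}

\subsection{Proof of Theorem~\ref{th:local}}\label{s:local}

Take $b$ and $\nu$ from Proposition~\ref{prop:tilt}, and set $\psi(v)=\langle u,u-v\rangle$. Then $\nu=Z^{-1}e^{-bN\psi(\pi_L)}\mu$ for a constant $Z$. The function $\psi$ is continuous and $\psi(u)=0$. Let $O$ be any open neighbourhood of $u$ contained in $\{\psi<\e/b\}$. On $\cR$ we have $\mu\le Ze^{\e N}\nu$. Thus, for any $g$,
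\begin{align*}
\mu(\cR)\var_{\mu_\cR}(g)&\le Ze^{\e N}\var_\nu(g)\le Ze^{2\e N}\cE_\nu(g)\\
&=e^{2\e N}\sum_\sigma\mu(\sigma)e^{-bN\psi(\pi_L(\sigma))}\sum_{\sigma'\sim\sigma}[g(\sigma')-g(\sigma)]^2 .
\end{align*}
The configurations with $\psi(\pi_L)>-\e/b$ contribute at most $Ce^{3\e N}\cD(g)$. By (H2) and \eqref{eq:extreme}, $I$ is infinite on the closed set $\{\psi\le-\e/b\}$. So the other configurations have total mass at most $e^{-MN}$ for every $M$, while $\psi$ is bounded. Hence, for every $M$ and every constant $y$,
\[
\mu(\cR)\var_{\mu_\cR}(g)\le Ce^{3\e N}\cD(g)+e^{-MN}\|g-y\|_\infty^2 .
\]
We apply this to the function $g$ of \eqref{eq:smooth}, with $y=\mu(f)$ and $M=K$:
\[
\mu(\cR)\var_{\mu_\cR}(f)\le2\|f-g\|^2+2\mu(\cR)\var_{\mu_\cR}(g)\le e^{5\e N}\cD(f).
\]
Since $\e$ was arbitrary, the theorem follows.\qed

\section{Working with wells}

\subsection{Proof of Lemma~\ref{lem:wells}}\label{s:topology}

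Suppose that two $a$-wells with bottoms $u,u'$ intersect, and that $I(u')\le I(u)$. Then the second is contained in the first, so $I(u')=I(u)$ and the wells are equal. In particular, bottoms of distinct $a$-wells satisfy
\begin{equation}\label{eq:sep}
\Phi(u,u')>\max(I(u),I(u'))+a .
\end{equation}
So the existence of $k$ wells implies $\Gamma_k>a$. Next,
\begin{equation}\label{eq:contains}
\text{if $I(v)<\infty$, then $W(v,I(v)+a)$ contains an $a$-well.}
\end{equation}
Indeed, it contains the well $W(u,I(u)+a)$, where $u$ minimizes $I$ on $W(v,I(v)+a)$. If $\Gamma_k>a$, there are $k$ profiles satisfying \eqref{eq:sep} pairwise. The corresponding sets in \eqref{eq:contains} are disjoint, so there are $k$ wells.

The last assertion follows from a slightly more general fact:
\begin{equation}\label{eq:nbhd}
\begin{gathered}
\text{any open $V\supset W(u,z)$ contains the closure of an open $O\supset W(u,z)$}\\
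\text{with $I>z$ on $\partial O$.}
\end{gathered}
\end{equation}
To see it, recall that a component of a compact metric space is the intersection of the closed and open subsets that contain it. So there is a relatively closed and open subset of $\{I\le z\}$ lying between $W(u,z)$ and $V$. A small metric neighbourhood of this subset is a suitable $O$.\qed

\subsection{Proof of Theorem~\ref{th:spectrum}}\label{s:spectrum}

\emph{Upper bound on the eigenvalues.} Let $O$ be open with $I>z$ on $\partial O$. By compactness and semicontinuity there is $c>0$ such that $I\geq z+4c$ on a closed neighbourhood of $\partial O$. One jump moves $\pi_L$ by $O(L^{-d})$ in $L^1$, and $\cP$ is convex. So a jump of $\pi_L$ into or out of $O$ starts in this neighbourhood, and
\begin{equation}\label{eq:flux}
\cD(\one_{\{\pi_L\in O\}})\le e^{-(z+3c)N}.
\end{equation}
For adapted neighbourhoods of $k$ distinct $a$-wells we also have $\mu(\cR_i)\geq e^{-(I(u_i)+c)N}$. Therefore, for some $c>0$,
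\begin{equation}\label{eq:cond}
\cD(\one_{\cR_i})\le e^{-(a+2c)N}\mu(\cR_i).
\end{equation}
As the $\cR_i$ are disjoint,
\begin{equation}\label{eq:span}
\cD(f)\le2e^{-(a+2c)N}\|f\|^2\quad\text{for }f\in\operatorname{span}(\one_{\cR_1},\dots,\one_{\cR_k}).
\end{equation}
Thus $\gamma_k\le e^{-aN}$ whenever $0<a<\Gamma_k$. Since also $\gamma_k\le CL^d$, we get $\limsup N^{-1}\ln\gamma_k\le-\Gamma_k$. By Lemma~\ref{lem:rough}, this shows that $\Gamma_2<\infty$, so $\Phi$ is finite.

\emph{Lower bound on the eigenvalues.} Fix $\e>0$. For each $u$ with $I(u)<\infty$, choose a neighbourhood $O_u$ as in Theorem~\ref{th:local}, so small that $I\geq I(u)-\e$ on its closure. Put $\cR_u=\{\pi_L\in O_u\}$ and $f_u=\mu_{\cR_u}(f)$. Then
\[
e^{-(I(u)+\e)N}\le\mu(\cR_u)\le e^{-(I(u)-2\e)N}.
\]
We claim that, for any fixed $u$ and $v$,
\begin{equation}\label{eq:chain}
(f_u-f_v)^2\le e^{(\Phi(u,v)+3\e)N}\cD(f).
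\end{equation}
Let $z=\Phi(u,v)$. Since $W(u,z)$ is compact and connected, it contains points $u=v_0,v_1,\dots,v_m=v$ such that each $O_{v_i}\cap O_{v_{i+1}}$ meets $W(u,z)$. By (H2), $\mu(\cR_{v_i}\cap\cR_{v_{i+1}})\geq e^{-(z+\e)N}$. By Theorem~\ref{th:local},
\[
\mu(\cR_{v_i}\cap\cR_{v_{i+1}})(f_{v_i}-f_{v_{i+1}})^2\le4e^{\e N}\cD(f).
\]
Since $m$ does not depend on $L$, \eqref{eq:chain} follows.

Take $K$ from \eqref{eq:smooth}, and cover $\{I\le K+2\}$ by the sets $O_v$ with $v$ in a finite set $\mathcal U$. The set $\cR_\infty$ of configurations that belong to no $\cR_v$, $v\in\mathcal U$, has mass at most $e^{-(K+1)N}$. So, by \eqref{eq:smooth},
\[
\|f\one_{\cR_\infty}\|^2\le2\|f-g\|^2+2\mu(\cR_\infty)\|g\|_\infty^2\le2e^{\e N}\cD(f)+2e^{-N}\|f\|^2 .
\]
Also $\|f\one_{\cR_v}\|^2\le e^{\e N}\cD(f)+\mu(\cR_v)f_v^2$. Summing these bounds gives
\begin{equation}\label{eq:cover}
\|f\|^2\le e^{3\e N}\Big(\cD(f)+\sum_{v\in\mathcal U}e^{-I(v)N}f_v^2\Big).
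\end{equation}
By the min-max principle, $\gamma_{|\mathcal U|+1}\geq e^{-3\e N}$. Together with the upper bound, this gives $\Gamma_{|\mathcal U|+1}\le3\e$. So $\Gamma_k\to0$, and there are finitely many $a$-wells for each $a>0$.

Let $u_1,\dots,u_m$ be bottoms of all the $a$-wells. By \eqref{eq:contains}, for each $v\in\mathcal U$ there is $i$ with $I(u_i)\le I(v)$ and $\Phi(v,u_i)\le I(v)+a$. By \eqref{eq:chain},
\[
e^{-I(v)N}f_v^2\le2e^{(a+3\e)N}\cD(f)+2e^{-I(u_i)N}f_{u_i}^2 .
\]
Inserting this in \eqref{eq:cover}, we reach
\begin{equation}\label{eq:main}
\|f\|^2\le e^{(a+7\e)N}\cD(f)+e^{4\e N}\sum_{i=1}^me^{-I(u_i)N}f_{u_i}^2 .
\end{equation}
If $a>\Gamma_k$, then $m\le k-1$, and the min-max principle gives $\gamma_k\geq e^{-(a+7\e)N}$. This proves the limit.

Finally, the mixing time lies between $\gamma_2^{-1}\ln2$ and $\gamma_2^{-1}\ln(4/\min\mu)$, and $\min\mu\geq e^{-CL^d}$.\qed

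\section{From the spectrum to the exponential law}\label{s:exp}

In this section we fix $c>0$ such that \eqref{eq:cond} holds and $\gamma_{k+1}\geq e^{-(a-2c)N}$. This is possible because $a>\Gamma_{k+1}$. The constants in the two theorems may be smaller than $c$.

\subsection{Proof of Theorem~\ref{th:thermal}}\label{s:thermal}

At equilibrium, jumps out of $\cR_i$ occur at rate $\cD(\one_{\cR_i})$. Hence
\begin{equation}\label{eq:stay}
\PP_{\mu_{\cR_i}}(X\text{ leaves }\cR_i\text{ by time }t)\le te^{-(a+2c)N}.
\end{equation}
Started from $\mu_{\cR_i}$, the law of $X(t)$ is bounded by $\mu/\mu(\cR_i)$. Its distance to $\mu_{\cR_i}$ is thus the probability that $X(t)\notin\cR_i$. This proves i).

For ii), let $\Pi$ be the orthogonal projection on the first $k$ eigenfunctions, and $\Pi'$ the orthogonal projection on the span of the $\one_{\cR_i}$. For all $f$ we have $\|f-\Pi f\|^2\le\cD(f)/\gamma_{k+1}$. The two projections have the same rank, so \eqref{eq:span} gives
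\[
\|\Pi-\Pi'\|=\|(1-\Pi)\Pi'\|\le e^{-cN}.
\]
We now use entropy dissipation, as is done for locally stationary distributions in \cite{LMRRW}. Let $g_s$ be the density of $X(s)$ with respect to $\mu$. The entropy $\mu(g_s\ln g_s)$ is initially at most $CL^d$, and it decreases at rate $\cD(g_s,\ln g_s)\geq4\cD(\sqrt{g_s})$. So for some $s\le e^{aN}$ the unit vector $f=\sqrt{g_s}$ satisfies $\cD(f)\le CL^de^{-aN}$. It follows that $\|f-\Pi'f\|\le e^{-cN/2}$, and by Cauchy--Schwarz
\[
\mu\big(|g_s-(\Pi'f)^2|\big)\le2e^{-cN/2}.
\]
The measure $(\Pi'f)^2\mu$ is a nonnegative combination of the $\mu_{\cR_i}$. Thus the law of $X(s)$ is exponentially close to a mixture of them. By i), this remains true at time $e^{aN}$. For later times $t$, apply the Markov property at time $t-e^{aN}$.\qed

\subsection{Proof of Theorem~\ref{th:exp}}\label{s:transition}

Write $I_j=I(u_j)$ and $z^*=I_1+\Delta$. Let $\phi\le\phi'$ be the two smallest eigenvalues of $\mathcal A=-\mathcal L+\lambda\one_B$. The quadratic form of $\mathcal A$ is $\cD_\lambda(f)=\cD(f)+\lambda\|f\one_B\|^2$.

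\emph{Lower bounds on $\phi$ and $\phi'$.} In Section~\ref{s:spectrum}, choose $O_{u_j}\subset O_j$. For $j\neq1$ we have
\[
f_{u_j}^2\le\|f\one_B\|^2/\mu(\cR_{u_j})\le e^{(I_j+a+\e)N}\cD_\lambda(f).
\]
Thus \eqref{eq:main} gives
\[
\|f\|^2\le e^{(a+8\e)N}\cD_\lambda(f)+e^{(4\e-I_1)N}f_{u_1}^2 .
\]
With $8\e\le c$, this implies $\phi'\geq e^{-(a+c)N}$. Now take $j\ne1$ with $\Phi(u_1,u_j)=z^*$. By \eqref{eq:sep}, $I_j+a<z^*$. So \eqref{eq:chain} yields $f_{u_1}^2\le4e^{(z^*+3\e)N}\cD_\lambda(f)$, and therefore $\phi\geq e^{-(\Delta+9\e)N}$.

\emph{Upper bound on $\phi$.} Fix $a'\in(\Gamma_{k+1},a)$. The $a'$-wells are then the $k$ sets $W(u_j,I_j+a')\subset W_j$. For $z<z^*$ and $j\ne1$, the set $W(u_1,z)$ is disjoint from $W_j$, since $\Phi(u_1,u_j)>\max(z,I_j+a)$. Put
\[
z_0=\max(I_1+a,\ z^*-a+a')<z^* .
\]
The smallness condition of the theorem is that $\overline{O_j}$ be disjoint from $W(u_1,z_0)$ for all $j\neq1$.

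Let $z_0\le z<z^*$, and let $v\in W(u_1,z)$ satisfy $I(v)\le z-a$. The set $W(v,I(v)+a')$ is contained in $W(u_1,z)$. By \eqref{eq:contains} it contains an $a'$-well, which can only be that of $u_1$. Since $I(v)+a'\le z_0$, we get $v\in W(u_1,z_0)$.

So $W(u_1,z)$ is disjoint from the compact sets $\overline{O_j}\cap\{I\le z-a\}$, $j\neq1$. By \eqref{eq:nbhd}, it has an open neighbourhood $O$ whose closure avoids these sets, with $I>z$ on $\partial O$. For $f=\one_{\{\pi_L\in O\}}$, (H2) and \eqref{eq:flux} give
\[
\cD_\lambda(f)\le2e^{-zN},\qquad\|f\|^2\geq e^{-(I_1+o(1))N}.
\]
Letting $z$ increase to $z^*$, we conclude that $\phi=e^{-(\Delta+o(1))N}$.

\emph{The law of $\cT$.} Let $f=\one_{\cR_1}/\sqrt{\mu(\cR_1)}$. By \eqref{eq:cond}, $\cD_\lambda(f)\le e^{-(a+2c)N}\le e^{-cN}\phi'$. So the component of $f$ orthogonal to the ground state of $\mathcal A$ has squared norm at most $e^{-cN}$. For all $t$, therefore,
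\[
\big|\PP_{\mu_{\cR_1}}(\cT>t,\ X(t)\in\cR_1)-e^{-\phi t}\big|=\big|\mu(f\,e^{-t\mathcal A}f)-e^{-\phi t}\big|\le e^{-cN}.
\]
It remains to bound the probability of $\{\cT>t,\ X(t)\notin\cR_1\}$. Put $t_0=e^{(a+c)N}$. For $t\le2t_0$, \eqref{eq:stay} gives the bound $2e^{-cN}$.

For $t>2t_0$, Theorem~\ref{th:thermal} shows that the law of $X(t-t_0)$ is exponentially close to a mixture of the $\mu_{\cR_j}$. From $\mu_{\cR_j}$, the process stays in $\cR_j$ for a time $t_0$, except with probability $e^{-cN}$. If $j=1$, this gives $X(t)\in\cR_1$. If $j\ne1$, it gives $\cT\le t$ unless the clock is silent during that time, which has probability $e^{-\lambda t_0}$. This proves the first assertion.

Finally, $\PP_{\mu_{\cR_1}}(\cT>t)\le\mu(\cR_1)^{-1/2}e^{-\phi t}\le e^{(I_1+1)N-\phi t}$. We integrate this bound for $\phi t>(I_1+2)N$ and use the first assertion for smaller $t$. This gives $\phi\,\mathbb E_{\mu_{\cR_1}}[\cT]\to1$.\qed

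\section{Examples}\label{s:examples}

\subsection{Ising and Potts models: proof of Corollary~\ref{cor:potts}}\label{s:check}

Both hypotheses are known equilibrium results.

When the free and wired random-cluster measures coincide, every translation invariant Gibbs measure is a mixture of the $q$ ordered phases; see \cite{Pf}, and \cite{Bo2} for $q=2$. These phases are distinct for regular $\beta$, and they are factors of i.i.d.\ fields \cite{HJL}. This is (H1).

For $h=0$ and regular $\beta$, the phase profile satisfies the large deviation principle with speed $L^{d-1}$ and rate $\mathcal F-\min\mathcal F$. This is the main theorem of Cerf and Pisztora \cite{CP} for domains with mixed boundary conditions. For the Ising model on the torus it is proved in the $L^1$ part of \cite{BIV}. These works use the colour frequencies in mesoscopic boxes and the $L^1$ topology. Testing against continuous functions gives the weak$^*$ statement for $\pi_L$.

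The field multiplies the weights by $\exp\{N(\langle h,\pi_L\rangle+o(1))\}$, uniformly in the configuration. Varadhan's lemma then gives (H2) for general $h$.\qed

\subsection{Tunnelling: proof of Theorem~\ref{th:ising}}\label{s:ising}

\subsubsection*{There are at most two wells}
Let $a>0$, and take adapted neighbourhoods of all the $a$-wells. Let $W\subset O$ be one of the wells with its neighbourhood, and let $I_W=\min_WI$. If $v\in O$ and $I(v)\le I_W$, then $W(v,I(v)+a)$ cannot cross $\partial O$. By \eqref{eq:contains} it contains a well, which must be $W$. Hence $v\in W$ and $I(v)=I_W$.

Choose a bottom $E$ of $W$ of maximal volume. Extend it to $\R^d$, by periodicity for the torus and by reflections in the faces for the box. For a small vector $y$ parallel to a coordinate axis, set
\[
E^+=(E+y)\cup(E-y),\qquad E^-=(E+y)\cap(E-y).
\]
These sets are invariant under the same translations or reflections as $E$. The $\tau$-perimeter is submodular, and it is invariant under translations and coordinate reflections. Computing it over one period, we get $I(E^+)+I(E^-)\le2I(E)$.

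Both sets tend to $E$ in $L^1$ as $y\to0$, so they lie in $O$ for small $y$. By the previous paragraph, both are bottoms of $W$. Maximality gives $|E^+\cap\Omega|\le|E\cap\Omega|$, which forces $E+y=E-y$ almost everywhere. This holds for all small $y$ along each axis, so $E$ is $\emptyset$ or $\Omega$.

Thus $\Gamma_3=0$. The $a$-wells of $\emptyset$ and $\Omega$ are distinct exactly when $a<\Phi(\emptyset,\Omega)$, so $\Gamma_2=\Phi(\emptyset,\Omega)$. A connected family joining $\emptyset$ to $\Omega$ contains a set of half the volume, so $\Phi(\emptyset,\Omega)>0$ by the relative isoperimetric inequality. The asymptotics of $\gamma_2$ and $\gamma_3$ now follow from Theorem~\ref{th:spectrum}.

\subsubsection*{The width of a box}
Let $\Omega=(0,A)\times(0,1)^{d-1}$ and $\tau_0=\tau(1,0,\dots,0)$. The sets $\{x_1<s\}$ show that the width is at most $\tau_0$. For the converse, it is enough to prove $I(E)\geq\tau_0$ when $|E|=A/2$. Convexity and symmetry give $\tau(n)\geq\tau_0|n|_\infty$. Let $P_\infty$ and $P_1$ be the perimeters in $\Omega$ associated with the norms $|\cdot|_\infty$ and $|\cdot|_1$. By a \emph{slab} we mean a subset of $\Omega$ of the form $(s,s+\frac12)\times(0,1)^{d-1}$.

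\begin{lemma}\label{lem:slab}
There is $\delta=\delta(d)\in(0,\frac18)$ with the following property. If $E$ misses at most a volume $\delta$ of one slab and occupies at most a volume $\delta$ of a disjoint slab, then $P_\infty(E)\geq1$.
\end{lemma}

\begin{proof}
We may assume that the first slab is on the left, and we shift coordinates so that it is $\{0<x_1<\frac12\}$. For $\frac14<s<\frac12$, let $v(s)$ be the volume of the complement of $E$ in $\{0<x_1<s\}$, and let $p(s)$ be the part of $P_\infty(E)$ in this region. The relative isoperimetric inequality gives $p(s)\geq c_dv(s)^{1-1/d}$.

If $v'(s)>p(s)$ almost everywhere, then $v(\frac12)\geq(c_d/4d)^d$, which is false for small $\delta$. So, for $s$ in a set of positive measure, the complement of $E$ has area at most $p(s)$ in the section $x_1=s$. In the same way, there is a section $x_1=s'$ of the second slab in which the area of $E$ is at most the part $p'$ of $P_\infty(E)$ lying to its right. Between the two sections, the integral of $|n_1|$ over the reduced boundary of $E$ is at least $1-p(s)-p'$. Adding the three contributions gives the result.
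\end{proof}

In case i), suppose that $|E|=A/2$ and $P_\infty(E)<1$, and cut $\Omega$ into $\lfloor2A\rfloor$ slabs and a remainder. By the relative isoperimetric inequality, the number of slabs in which both $E$ and its complement have volume more than $\delta$ is bounded in terms of $d$. For $A\geq A_0(d)$, the volume constraint then forces one nearly full slab and one nearly empty slab. This contradicts Lemma~\ref{lem:slab}.

In case ii) we use the Peierls bounds $(\beta-C_d)|n|_1\le\tau(n)\le\beta|n|_1$. If the claim failed along a sequence $\beta\to\infty$, we would have sets $E_\beta$ of volume $\frac12$ with $P_\infty(E_\beta)<1$ and $\limsup P_1(E_\beta)\le1$. A subsequence converges in $L^1$ to a set $E$ with $|E|=\frac12$ and $P_1(E)\le1$. Let $\var_i$ be the variance along a line in direction $i$. For $\one_E$ it is at most $\frac14$, and it vanishes unless $\one_E$ jumps on that line. The Efron--Stein inequality gives
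\[
\tfrac14=\var(\one_E)\le\sum_i\int\var_i(\one_E)\le\tfrac14P_1(E)\le\tfrac14 .
\]
Equality in the Efron--Stein inequality makes $\one_E$ a sum of functions of one coordinate. Being an indicator, it depends on a single coordinate, and $P_1(E)\le1$ then makes $E$ a half-cube. After a permutation of the axes, Lemma~\ref{lem:slab} applies to $E_\beta$ for large $\beta$ in the subsequence. This is a contradiction.\qed

\end{document}
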